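\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\capa}{cap}
\newcommand{\bR}{\mathbb R}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Characterization and stability of the scale invariant Harnack inequality for elliptic equations with arbitrary lower order coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition for nonnegative solutions to $-\dive(A\nabla u+bu)+c\nabla u+du=0$ to satisfy the scale invariant Harnack inequality, with no quantitative assumption on $b,c,d$. A standard change of unknown brings the operator to the form $-\dive(A\nabla u)+\beta\nabla u$, with $\dive\beta=0$ and a new, possibly degenerate, matrix $A$. Our condition consists of two inequalities between capacities, which depend on this matrix only up to bounded factors. Consequently, the Harnack inequality survives replacing $A$ by any comparable measurable matrix, multiplying $\beta$ by any nonzero constant, and passing to the adjoint. In Euclidean domains, this extends the stability theorem of Barlow and Murugan to nonsymmetric operators, without a sector condition. In particular, if a divergence free drift admits the Harnack inequality together with the Laplacian, then it does so together with every uniformly elliptic matrix. We also obtain a common generalization of the Harnack inequalities of Moser and of Krylov and Safonov, and we show that drifts satisfying our condition need not belong to any scale invariant space.
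\end{abstract}

\section{Introduction}

This article concerns operators of the form
\[
\cL u=-\dive(A\nabla u+bu)+c\nabla u+du
\]
in open sets $\Omega\subseteq\bR^n$, $n\geq2$, and the question of which of them satisfy the scale invariant Harnack inequality. By this we mean that, for a single constant $K$,
\begin{equation}\label{H}
\sup_Bu\leq K\inf_Bu\tag{H}
\end{equation}
for every ball $B$ with $\overline{2B}\subseteq\Omega$ and every nonnegative solution $u$ in $2B$.

Our starting point is the article \cite{Sak}, in which Sakellaris finds the best sufficient conditions for \eqref{H} among Lorentz spaces. For $n\geq3$ and uniformly elliptic $A$, these are $b\in L^{n,1}$, $c\in L^{n,q}$ with $q<\infty$ and $d\in L^{\frac n2,1}$, with either $b,d$ or $c,d$ small. Two features of this theorem are typical of the subject: the hypothesis is a bound in a scale invariant space, and the matrix enters only through its ellipticity constants. We ask what the exact condition for \eqref{H} is, and whether these two features are forced. It will turn out that the first is not, while the second is, once the operator is suitably normalized.

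The normalization is classical. If $h$ and $h^*$ are positive solutions for $\cL$ and its adjoint, then $v\mapsto h^*\cL(hv)$ is an operator of the form
\begin{equation}\label{eq:L}
Lv=-\dive(A\nabla v)+\beta\nabla v,\qquad\dive\beta=0,
\end{equation}
where the old matrix has been multiplied by $hh^*$. So we consider \eqref{eq:L} with $A$ comparable to a symmetric matrix $a$, which may be very degenerate, and we assume no relation between the sizes of $\beta$ and $a$. The coefficients will satisfy mild local assumptions, which give a meaning to the equation and do not enter any constant.

For a function $0\leq\psi\leq1$ in a ball $D$, we introduce the energy
\begin{equation}\label{eq:energy}
\cE_D(\psi)=\inf\left\{\int_D\left(a\nabla\psi\cdot\nabla\psi+aV\cdot V+\rho\right):\ \rho\geq0,\ \ \beta\nabla\psi\leq\dive(aV)+\rho\ \text{ in }D\right\}.
\end{equation}
This is the Dirichlet integral, plus a cost for letting $\psi$ increase along the flow of $\beta$. For subsets of a ball $B$, it defines the two capacities
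\begin{equation}\label{eq:caps}
\begin{split}
\capa_B(E)&=\inf\left\{\cE_{2B}(\psi):\ \psi=0\text{ on }\partial(2B),\ \psi=1\text{ in }E\right\},\\
\capa_B(E_0,E_1)&=\inf\left\{\cE_{2B}(\psi):\ \psi=0\text{ in }E_0,\ \psi=1\text{ in }E_1\right\}.
\end{split}
\end{equation}
Our main result, Theorem~\ref{Criterion}, is that $L$ satisfies \eqref{H} if and only if, for some $M\geq1$ and every ball $B$ with $\overline{2B}\subseteq\Omega$,
\begin{align}
\capa_B(B)&\leq M\left(\frac{r_B}{r_{B'}}\right)^{M}\capa_B(B')&&\text{for all balls }B'\subseteq B,\tag{D}\label{D}\\
\min\left\{\capa_B(E_0),\capa_B(E_1)\right\}&\leq M\capa_B(E_0,E_1)&&\text{for all measurable }E_0,E_1\subseteq B.\tag{P}\label{P}
\end{align}
Here $r_B$ is the radius of $B$. The first is a doubling condition, and the second plays the role of a Poincar\'e inequality. The constants $K$ and $M$ control each other. The corresponding criterion for $\cL$, with all lower order coefficients present, is Theorem~\ref{General}.

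Conditions \eqref{D} and \eqref{P} involve $a$ and $\beta$, but not $A$. This leads to the stability of the Harnack inequality (Theorem~\ref{Stability}): if \eqref{H} holds for $L$, then it holds for
\[
-\dive(A'\nabla v)+s\beta\nabla v
\]
whenever $A'$ is a measurable matrix comparable to $A$ and $s\neq0$. For $A=I$ and $\beta=0$, this is Moser's theorem. In general it says that, for any divergence free drift, the passage from the Laplacian to measurable coefficients is always possible, and that the amplitude of the drift is irrelevant. Adding a drift in $BMO^{-1}$, and right hand sides in the spaces of \cite{Sak}, is also allowed (Corollary~\ref{DivFree}). Starting instead from the theorem of Krylov and Safonov, we obtain the Harnack inequality for equations that have a rough part in divergence form and a rough part in nondivergence form (Corollary~\ref{Mixed}).

Finally, we show that the criterion cannot be replaced by membership in a scale invariant space. In Proposition~\ref{Example} we construct a smooth divergence free field $\beta$ such that $-\Delta+\beta\nabla$ satisfies \eqref{H} in $\bR^n$, although the fields $R\beta(Rx)$, $R>0$, are unbounded even as distributions. We also show, in Remark~\ref{NeedDivFree}, that stability is false for a fixed drift which is not divergence free. For this reason, the criterion for $\cL$ cannot be stated in terms of $b,c,d$ alone.

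\subsection*{The techniques}

The iterations of De Giorgi and Moser need cutoff functions on which the drift term can be estimated, and a measure for which a Sobolev inequality holds. We are given neither, so we measure level sets by capacity. This is suitable for a stability theorem because the capacity of $L$, defined by an obstacle problem, is comparable to $\capa_B$ regardless of the size of $\beta$ (Proposition~\ref{Compare}). With this comparison, the necessity of \eqref{D} and \eqref{P} follows from estimates on capacitary potentials (Section~\ref{secNec}).

Local boundedness is shown in two steps (Section~\ref{secLocal}). First, \eqref{D} and \eqref{P} imply that capacity is almost additive on sets of small capacity. Hence, among many concentric layers, there is one that carries only a small fraction of the capacity of a level set. Second, the maximum principle transfers this smallness to a higher level set inside the layer, and this gain replaces the Sobolev inequality in De Giorgi's iteration. Selecting a layer and then using the maximum principle is a device of Safonov (see \cite[Theorem 2.5$'$]{NU}), and a related induction appears in \cite[Section 4]{Sak}. There the layer is selected according to the norm of the coefficients, while here it depends on the solution.

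The lower bound for supersolutions (Section~\ref{secHarnack}) comes from applying \eqref{P} to a truncated logarithm. Here it matters that the constraint in \eqref{eq:energy} is an inequality, since this lets us discard a large term of favorable sign; Poincar\'e inequalities for subsolutions serve a similar purpose in kinetic theory \cite{GM}. The two bounds are combined by the growth lemma argument of Landis \cite{Lan} and Safonov, in the form of \cite[Theorem 2.5]{NU}. The examples are given in Section~\ref{secOpt}.

\subsection*{Past works}

Without lower order terms, \eqref{H} is due to Moser \cite{Mos} for uniformly elliptic operators in divergence form, and to Krylov and Safonov \cite{KrS} in nondivergence form. Scale invariant sufficient conditions on the lower order terms were given, among others, by Nazarov and Ural'tseva \cite{NU}, Mourgoglou \cite{Mou} and Sakellaris \cite{Sak}. For divergence free drifts, Seregin, Silvestre, \v Sver\'ak and Zlato\v s \cite{SSSZ} proved the Harnack inequality in the class $BMO^{-1}$; see also \cite{QX}. By a theorem of Maz'ya and Verbitsky \cite{MV}, this is exactly the class in which the drift term defines a bounded form, that is, in which the sector condition holds. Sufficient conditions of a different kind, in terms of coarse-grained ellipticity, were found recently in \cite{AADKM,AAKT}.

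Necessary and sufficient conditions have mostly been studied for symmetric operators. Grigor'yan \cite{Gri} and Saloff-Coste \cite{SC} characterized the parabolic Harnack inequality, and Lierl and Saloff-Coste \cite{LS} allowed an antisymmetric part which is dominated by the symmetric part. The stability of the elliptic inequality stayed open much longer. After work of Barlow \cite{Bar} and Bass \cite{Bas}, who related it to capacities, it was proved by Barlow and Murugan \cite{BM}, and in greater generality by Barlow, Chen and Murugan \cite{BCM}. These are the results closest to ours, and they contain the symmetric case of Theorem~\ref{Stability} in $\bR^n$. They apply to symmetric Dirichlet forms on general metric spaces, which we do not consider. Their proofs construct a new measure and a new metric, and go through the stability of parabolic Harnack inequalities. The hypotheses in that parabolic theory were recently simplified by Eriksson-Bique \cite{EB}. We do not use this route, and we know of no earlier characterization or stability theorem for \eqref{H} in which the antisymmetric part is unrestricted.

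The energy \eqref{eq:energy} is a one-sided relaxation of the functionals in the Dirichlet principles for nonreversible processes, due to Gaudilli\`ere and Landim \cite{GL} and Landim, Mariani and Seo \cite{LMS}. For $a=I$ and $\beta=0$, condition \eqref{P} is a form of Maz'ya's capacitary Poincar\'e inequality \cite{Maz}. Our example uses the growth of effective diffusivity under repeated homogenization, a mechanism which appears in \cite{BO,AV}.

\section{Preliminaries}

\subsection{Definitions}\label{secDef}

Balls are open, and $tB$ is the concentric dilate of $B$. We call $B$ \emph{admissible} if $\overline{2B}\subseteq\Omega$. If $B'\subseteq B$ are balls, then $2B'\subseteq2B$, so subballs of admissible balls are admissible. All sets are measurable, and inequalities, suprema and infima are understood up to sets of Lebesgue measure zero.

We fix a measurable, symmetric and positive definite matrix $a$, with $a$ and $a^{-1}$ locally bounded in $\Omega$, and we write $|\xi|_a^2=a\xi\cdot\xi$. For $\Lambda\geq1$, the class $\cM(a,\Lambda)$ consists of the measurable matrices $A$, not necessarily symmetric, such that
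\[
A\xi\cdot\xi\geq\Lambda^{-1}|\xi|_a^2,\qquad|A\xi\cdot\eta|\leq\Lambda|\xi|_a|\eta|_a\qquad\text{for all }\xi,\eta\in\bR^n.
\]
This class is closed under transposition, and its members satisfy $|a^{-1}A\xi|_a\leq\Lambda|\xi|_a$.

By a \emph{divergence free drift} we mean a vector valued distribution $\beta$ such that, in every ball $D\Subset\Omega$, we have $\beta=\dive F$ (that is, $\beta_i=\sum_j\partial_jF_{ij}$) for some bounded antisymmetric matrix $F$. By Lemma~\ref{Stream}, this includes all divergence free fields in $L^p_{\loc}$, $p>n$. For $u\in W^{1,2}(D)$, the distribution $\beta\nabla u$ is given by $\varphi\mapsto\int_DF\nabla u\cdot\nabla\varphi$. It does not depend on the choice of $F$, and it is the usual product when $\beta\in L^2_{\loc}$.

For $A\in\cM(a,\Lambda)$, the operator $L$ in \eqref{eq:L} has the bilinear form
\[
\ell(u,\varphi)=\int_D(A+F)\nabla u\cdot\nabla\varphi,\qquad\text{and}\qquad\ell(u,u)=\int_DA\nabla u\cdot\nabla u.
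\]
A function $u\in W^{1,2}_{\loc}$ is a subsolution if $\ell(u,\varphi)\leq0$ for all nonnegative test functions $\varphi$; supersolutions and solutions are defined accordingly. The adjoint $L^t$ corresponds to the pair $(A^T,-\beta)$. In each ball $D\Subset\Omega$, the matrix $A+F$ is bounded and uniformly elliptic. So solutions are continuous, the weak and strong maximum principles hold, and the positive part of a subsolution is a subsolution (see \cite[Chapter 8]{GT}). We use these facts only qualitatively.

In \eqref{eq:energy} and \eqref{eq:caps}, we take $\psi\in W^{1,2}$ with $0\leq\psi\leq1$, $V\in L^2$ and $\rho\in L^1$. The constraint is understood in the sense of distributions, so it can be tested against nonnegative bounded functions in $W_0^{1,2}$. The condition $\psi=0$ on $\partial(2B)$ means that $\psi\in W_0^{1,2}(2B)$, and the infimum of the empty set is $\infty$.

In this section, $C$ depends only on $n$ and $\Lambda$. In Section~\ref{secNec} it may also depend on $K$, and under the assumptions \eqref{D} and \eqref{P} it may also depend on $M$. All our conditions are invariant under translations and dilations.

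\subsection{Main lemmas}

We start with the capacitary potentials of $L$ and $L^t$, following Stampacchia \cite{Sta}.

\begin{lemma}\label{Potentials}
Let $D\Subset\Omega$ be a ball and $E\Subset D$. There exist $P_E,P_E^t\in W_0^{1,2}(D)$, with values in $[0,1]$ and equal to $1$ in $E$, such that
\begin{equation}\label{eq:pos}
\ell(P_E,\varphi)\geq0\quad\text{and}\quad\ell(\varphi,P_E^t)\geq0\qquad\text{if }\varphi\in W_0^{1,2}(D)\text{ and }\varphi\geq0\text{ in }E.
\end{equation}
Set $\gamma(E)=\gamma_D(E)=\ell(P_E,P_E)$. Then $\gamma(E)=\ell(P_E^t,P_E^t)$, and $\gamma(E)=0$ if and only if $|E|=0$. If $|E|>0$ and $v\in W_0^{1,2}(D)$ is bounded, then
\begin{equation}\label{eq:between}
\text{both }\ \ell(P_E,v)\ \text{ and }\ \ell(v,P_E^t)\ \text{ lie between }\ \gamma(E)\inf_Ev\ \text{ and }\ \gamma(E)\sup_Ev.
\end{equation}
Moreover, $\gamma$ is monotone and subadditive, and for $T\Subset D$ and $t>0$,
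\begin{equation}\label{eq:shadow}
P_E\geq t\text{ in }T\quad\Longrightarrow\quad\gamma(T)\leq t^{-1}\gamma(E).
\end{equation}
\end{lemma}
\begin{proof}
The form $\ell$ is bounded and coercive on $W_0^{1,2}(D)$, and the set $\mathcal K$ of $v\in W_0^{1,2}(D)$ with $v\geq1$ in $E$ is nonempty, closed and convex. By Stampacchia's theorem \cite[Chapter II]{KS}, there exists $P_E\in\mathcal K$ with $\ell(P_E,v-P_E)\geq0$ for all $v\in\mathcal K$. Taking $v=P_E+\varphi$ gives \eqref{eq:pos}. Taking $v=P_E^+$ and $v=\min\{P_E,1\}$ gives $0\leq P_E\leq1$. The function $P_E^t$ is constructed in the same way from $L^t$.

If $|E|=0$, then both potentials vanish; otherwise $P_E\not\equiv0$, so $\gamma(E)>0$. Applying \eqref{eq:pos} to $v-(\inf_Ev)P_E$ and to $(\sup_Ev)P_E-v$ gives the bounds for $\ell(P_E,v)$. Similarly we obtain the bounds for $\ell(v,P_E^t)$, with $\ell(P_E^t,P_E^t)$ in place of $\gamma(E)$. These two numbers coincide, since both are equal to $\ell(P_E,P_E^t)$.

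If $P_E\geq t$ in $T$, then $t\gamma(T)\leq\ell(P_E,P_T^t)\leq\gamma(E)$. This is \eqref{eq:shadow}, and it implies monotonicity. Finally, $\gamma(E\cup T)\leq\ell(P_E+P_T,P^t_{E\cup T})\leq\gamma(E)+\gamma(T)$.
\end{proof}

Note that $P_E$ is a supersolution in $D$, and that $\ell(P_E,\varphi)=0$ whenever $\varphi\in W_0^{1,2}(D)$ vanishes in $E$.

Since $F\nabla v\cdot\nabla v=0$, the chain rule takes the same form as in the absence of a drift:
\begin{equation}\label{eq:chain}
\ell(H(v),\varphi)=\ell(v,H'(v)\varphi)-\int H''(v)\,\varphi\,A\nabla v\cdot\nabla v.
\end{equation}
It holds for $H\in C^2$ and $v,\varphi\in W^{1,2}$, provided that $\varphi$, $H'(v)$ and $H''(v)$ are bounded. This gives a supply of functions with controlled energy.

\begin{lemma}\label{Composition}
Let $D\Subset\Omega$ be a ball, $v\in W^{1,2}(D)$, and $H\in C^2(\bR)$ with $0\leq H\leq1$ and $H'$ compactly supported. If $\ell(v,H'(v)\varphi)\leq0$ for all nonnegative $\varphi\in C_c^\infty(D)$, then
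\[
\cE_D(H(v))\leq C\int_D\left(H'(v)^2+H''(v)^-\right)|\nabla v|_a^2.
\]
\end{lemma}
\begin{proof}
Set $\psi=H(v)$. By \eqref{eq:chain}, $\beta\nabla\psi\leq\dive(A\nabla\psi)+H''(v)^-A\nabla v\cdot\nabla v$. So in \eqref{eq:energy} we can take $V=a^{-1}A\nabla\psi$ and $\rho=H''(v)^-A\nabla v\cdot\nabla v$.
\end{proof}

The next lemma is a weak type estimate for capacity.

\begin{lemma}\label{Weak}
Let $D\subseteq D'\Subset\Omega$ be balls, and $v\in W_0^{1,2}(D)$ with $0\leq v\leq1$. Suppose that, for some $V\in L^2(D)$ and some nonnegative $\rho\in L^1(D)$,
\[
\ell(v,v\varphi)\leq\int_D\left(aV\cdot\nabla(v\varphi)+\rho v\varphi\right)\qquad\text{for all }\varphi\in W^{1,2}(D)\text{ with }0\leq\varphi\leq1.
\]
If $v\geq t$ in $E\Subset D$, where $0<t\leq1$, then $\gamma_{D'}(E)\leq Ct^{-4}\int_D\left(|V|_a^2+\rho\right)$.
\end{lemma}
\begin{proof}
Set $W=\int_D(|V|_a^2+\rho)$. The choice $\varphi=1$ gives $\int_D|\nabla v|_a^2\leq CW$. Now extend $v$ by $0$, and let $\varphi$ be the potential $P_E^t$ in $D'$, so that $\int|\nabla\varphi|_a^2\leq\Lambda\gamma_{D'}(E)$. By \eqref{eq:between} and \eqref{eq:chain},
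\[
t^2\gamma_{D'}(E)\leq\ell(v^2,\varphi)\leq2\ell(v,v\varphi)\leq CW+CW^{\frac12}\gamma_{D'}(E)^{\frac12},
\]
and the estimate follows from Young's inequality.
\end{proof}

We can now compare the capacity of $L$ with the one in \eqref{eq:caps}, which does not involve $A$.

\begin{prop}\label{Compare}
Let $B$ be admissible, $E\subseteq B$, and let $D\Subset\Omega$ be a ball containing $2B$. Then
\begin{equation}\label{eq:compare}
\gamma_D(E)\leq C\capa_B(E),\qquad\capa_B(E)\leq C\gamma_{2B}(E).
\end{equation}
Moreover, if $P_E$ is the potential of $E$ in $2B$, then there exists $\psi_E\in W_0^{1,2}(2B)$ with values in $[0,1]$, equal to $1$ in $E$ and to $0$ in $\{P_E\leq\frac12\}$, such that
\begin{equation}\label{eq:localEnergy}
\cE_U(\psi_E)\leq C\int_U|\nabla P_E|_a^2\qquad\text{for every ball }U\subseteq2B.
\end{equation}
\end{prop}
\begin{proof}
Let $\psi$ be a competitor for $\capa_B(E)$, with $V,\rho$ as in \eqref{eq:energy}. For nonnegative bounded $\varphi\in W_0^{1,2}(2B)$,
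\begin{equation}\label{eq:competitor}
\ell(\psi,\varphi)\leq\int_{2B}\left((A\nabla\psi-aV)\cdot\nabla\varphi+\rho\varphi\right).
\end{equation}
So Lemma~\ref{Weak} applies to $v=\psi$, with $t=1$ and the field $a^{-1}A\nabla\psi-V$. This gives the first estimate.

Next, fix a nondecreasing $H\in C^2(\bR)$ with $H=0$ in $(-\infty,\frac12]$ and $H=1$ in $[1,\infty)$, and set $\psi_E=H(P_E)$. Since $H'(P_E)=0$ in $E$, we have $\ell(P_E,H'(P_E)\varphi)=0$ for all $\varphi\in C_c^\infty(2B)$. Lemma~\ref{Composition} then gives \eqref{eq:localEnergy}, and the case $U=2B$ is the second estimate in \eqref{eq:compare}.
\end{proof}

The last lemma will be needed for the reduction of $\cL$ to $L$.

\begin{lemma}\label{Stream}
Let $\beta\in L^2_{\loc}(\Omega)$ with $\dive\beta=0$. Suppose that on each compact subset of $\Omega$ there are $C',\alpha>0$ such that $\int_{B_s(x)}|\beta|\leq C's^{n-1+\alpha}$ for all small $s$. Then $\beta$ is a divergence free drift in the sense of Section~\ref{secDef}.
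\end{lemma}
\begin{proof}
Let $D\Subset D'\Subset\Omega$ be balls, and let $w$ be the Newtonian potential of $\beta\chi_{D'}$, so that $-\Delta w=\beta$ in $D'$. Summing over dyadic annuli shows that $\nabla w$ is bounded in $D'$. The matrix $F_{ij}=\partial_iw_j-\partial_jw_i$ satisfies $\dive F=\beta+\nabla\dive w$ in $D'$. Since $\dive w$ is harmonic in $D'$, its gradient is smooth and divergence free. By the Poincar\'e lemma, it is the divergence of a smooth antisymmetric matrix, which we subtract from $F$.
\end{proof}

\section{Capacity estimates}\label{secNec}

In this section we assume that $L$ satisfies \eqref{H}, and we deduce \eqref{D} and \eqref{P}. We fix an admissible ball $B$, which we may take to be $B_1=B_1(0)$. All potentials, and the capacity $\gamma$, are taken in $2B$.

\subsection{The main estimate}

The following lemma bounds potentials from below. For symmetric operators, estimates of this type go back to \cite{Bar}. Note that we obtain a bound for $L^t$ as well, although \eqref{H} is only assumed for $L$.

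\begin{lemma}\label{MainEstimate}
For every ball $B'\subseteq B$ of radius $s$, we have
\begin{equation}\label{eq:doubling}
\gamma(\tfrac32B)\leq Cs^{-C}\gamma(B').
\end{equation}
Moreover, for every $Z\subseteq B$,
\begin{equation}\label{eq:hitting}
\min\{P_Z,P_Z^t\}\geq\frac{\gamma(Z)}{C\gamma(B)}\quad\text{in }B.
\end{equation}
\end{lemma}
\begin{proof}
The function $w=P_{\frac12B'}$ is a positive solution in $U=2B\setminus\overline{\frac12B'}$. Set $m=\max_{\partial B'}w$. Any point of $\frac32B\setminus B'$ can be joined to any point of $\partial B'$, first moving towards the center of $B'$ and then along $\partial B'$. This path is covered by a chain of at most $C\log(2/s)$ balls whose doubles lie in $U$. Hence \eqref{H} gives $w\geq C^{-1}s^Cm$ in $\frac32B\setminus B'$. By the maximum principle, $P_{B'}\geq w/m$ in $2B\setminus B'$. Therefore $P_{B'}\geq C^{-1}s^C$ in $\frac32B$, and \eqref{eq:doubling} follows from \eqref{eq:shadow}.

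For \eqref{eq:hitting}, we may assume that $|Z|>0$. The function $P_Z$ is a solution in $2B\setminus\overline B$. If $m_1$ and $m_2$ are its minimum and maximum on $\partial(\frac32B)$, then $m_2\leq Cm_1$ by \eqref{H}. The maximum principle gives $P_Z\geq m_1$ in $\frac32B$, and $P_Z\leq m_2$ outside $\frac32B$. Since the gradient of $P^t_{\frac32B}$ vanishes in $\frac32B$, we obtain from \eqref{eq:between} that
\[
\gamma(Z)=\ell\big(P_Z,P^t_{\frac32B}\big)=\ell\big(\min\{P_Z,m_2\},P^t_{\frac32B}\big)\leq m_2\gamma(\tfrac32B)\leq Cm_1\gamma(B),
\]
where the last step uses \eqref{eq:doubling} with $B'=B$. This is the bound for $P_Z$.

Now let $T\subseteq B$ have positive measure. Using the bound just shown for $P_T$, and \eqref{eq:between} twice,
\[
\frac{\gamma(Z)\gamma(T)}{C\gamma(B)}\leq\gamma(Z)\inf_ZP_T\leq\ell(P_T,P_Z^t)\leq\gamma(T)\sup_TP_Z^t.
\]
Since $T$ is arbitrary, the bound for $P_Z^t$ follows.
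\end{proof}

\subsection{Necessity of the conditions}

We now use \eqref{eq:hitting} to turn a function that separates two sets into a function that vanishes on the boundary.

\begin{prop}\label{Necessity}
Let $A\in\cM(a,\Lambda)$, and suppose that $L$ satisfies \eqref{H}. Then \eqref{D} and \eqref{P} hold, with $M$ depending only on $n,\Lambda$ and $K$.
\end{prop}
\begin{proof}
Condition \eqref{D} follows from \eqref{eq:doubling} and \eqref{eq:compare}.

For \eqref{P}, let $\psi$ be a competitor for $\capa_B(E_0,E_1)$, let $V,\rho$ be as in \eqref{eq:energy}, and set $W=\int_{2B}(|\nabla\psi|_a^2+|V|_a^2+\rho)$. By subadditivity, one of the sets $B\cap\{\psi\leq\frac12\}$ and $B\cap\{\psi\geq\frac12\}$ has capacity $\gamma$ at least $\frac12\gamma(B)$.

Suppose that this is true for $Z=B\cap\{\psi\leq\frac12\}$, and set
\[
v=\big(P_Z-2(1-\psi)\big)^+.
\]
Since $0\leq v\leq P_Z$, we have $v\in W_0^{1,2}(2B)$. Also, $v=0$ in $Z$, while $v=P_Z\geq C^{-1}$ in $E_1$, by \eqref{eq:hitting}. If $\varphi\in W^{1,2}(2B)$ and $0\leq\varphi\leq1$, then $v\varphi$ vanishes in $Z$, and its gradient vanishes in $\{v=0\}$. Hence
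\[
\ell(v,v\varphi)=\ell(P_Z+2\psi,v\varphi)=2\ell(\psi,v\varphi).
\]
Estimate \eqref{eq:competitor} holds for $\psi$, so Lemma~\ref{Weak} gives $\gamma(E_1)\leq CW$.

In the other case we consider $1-\psi$, which is equal to $1$ in $E_0$ and satisfies $(-\beta)\nabla(1-\psi)\leq\dive(aV)+\rho$. The operator $L^t$ has the same capacity as $L$, and its potentials satisfy \eqref{eq:hitting}. So the same argument, applied to $L^t$, gives $\gamma(E_0)\leq CW$. In both cases, \eqref{P} follows from \eqref{eq:compare}.
\end{proof}

\section{Local boundedness}\label{secLocal}

In this section and in Section~\ref{secLower}, we assume that \eqref{D} and \eqref{P} hold and that $A\in\cM(a,\Lambda)$ is arbitrary. Given an admissible ball $B$, we write $\gamma=\gamma_{2B}$, and potentials are taken in $2B$ unless stated otherwise.

\subsection{The first step: small sets have almost additive capacity}

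Capacity is always subadditive. The reverse inequality holds, up to a constant, for sets whose capacity is small compared to the size of the pieces.

\begin{lemma}\label{Additive}
There exists $\varepsilon_0>0$, depending on $n,\Lambda$ and $M$, with the following property. Let $B$ be an admissible ball of radius $1$, and let $B^i\subseteq B$ be balls of radius $s$ whose centers are at least $s$ apart. If $E\subseteq B$ and $\gamma(E)\leq\varepsilon_0s^M\gamma(B)$, then
\[
\sum_i\gamma(E\cap B^i)\leq C\gamma(E).
\]
\end{lemma}
\begin{proof}
Set $Z=\{P_E\leq\frac12\}$. By \eqref{eq:shadow}, $\gamma(B^i\setminus Z)\leq2\gamma(E)$. Hence, by subadditivity, \eqref{D} and \eqref{eq:compare},
\[
\gamma(Z\cap B^i)\geq C^{-1}s^M\gamma(B)-2\gamma(E)\geq\gamma(E)\geq\gamma(E\cap B^i),
\]
provided that $\varepsilon_0$ is small. The function $\psi_E$ from Proposition~\ref{Compare} is a competitor for $\capa_{B^i}(Z\cap B^i,E\cap B^i)$. Since $2B^i\subseteq2B$, we can use \eqref{eq:compare}, then \eqref{P} in $B^i$, and then \eqref{eq:localEnergy}, to obtain
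\begin{align*}
\gamma(E\cap B^i)&=\min\left\{\gamma(Z\cap B^i),\gamma(E\cap B^i)\right\}\leq C\min\left\{\capa_{B^i}(Z\cap B^i),\capa_{B^i}(E\cap B^i)\right\}\\
&\leq C\cE_{2B^i}(\psi_E)\leq C\int_{2B^i}|\nabla P_E|_a^2.
\end{align*}
The overlap of the balls $2B^i$ is bounded in terms of $n$, and $\int_{2B}|\nabla P_E|_a^2\leq\Lambda\gamma(E)$. Summing over $i$ completes the proof.
\end{proof}

\subsection{The second step: the iteration}

We now show that a subsolution which is positive only in a set of small capacity is small in the interior.

\begin{prop}\label{DeGiorgi}
For every $\theta\in(0,1)$ there exists $\delta_\theta>0$, depending on $n,\Lambda,M$ and $\theta$, with the following property. If $B$ is admissible, $u\in W^{1,2}(B)$ is a subsolution with $u\leq1$, and
\[
\gamma(B\cap\{u>0\})\leq\delta_\theta\gamma(B),
\]
then $u\leq\theta$ in $\frac12B$.
\end{prop}
\begin{proof}
We may assume that $B=B_1$. For $j\geq0$, set
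\[
k_j=\theta(1-2^{-j}),\qquad r_j=\tfrac12+2^{-j-1},\qquad E_j=B_{r_j}\cap\{u>k_j\}.
\]
Fix $j$ and an integer $N\geq1$, set $s=2^{-j-2}/(3N)$, and assume that
\begin{equation}\label{eq:small}
\gamma(E_j)\leq\varepsilon_0s^M\gamma(B).
\end{equation}
Divide $B_{r_j}\setminus B_{r_{j+1}}$ into $N$ concentric layers of thickness $3s$, and let $U_1,\dots,U_N$ be their middle thirds. Cover each $U_l$ by the balls of radius $s$ centered at a maximal $s$-separated subset of $U_l$. Taken together, these balls satisfy the assumptions of Lemma~\ref{Additive}. By subadditivity, $\sum_l\gamma(E_j\cap U_l)\leq C\gamma(E_j)$. So, for some $l$, the set $E=E_j\cap U_l$ satisfies
\[
\gamma(E)\leq\frac CN\gamma(E_j).
\]

We have $u-k_j\leq P_E$ in $U_l$, because $P_E=1$ in $E$ and $u\leq k_j$ in $U_l\setminus E$. Since $u-k_j-P_E$ is a subsolution, the maximum principle extends this inequality to the ball enclosed by $U_l$, which contains $B_{r_{j+1}}$. Hence $P_E\geq k_{j+1}-k_j=\theta2^{-j-1}$ in $E_{j+1}$, and \eqref{eq:shadow} gives
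\[
\gamma(E_{j+1})\leq\frac{C_12^j}{\theta N}\gamma(E_j),
\]
where $C_1\geq1$ depends on $n,\Lambda$ and $M$.

We now choose $N=\lceil4^MC_12^j/\theta\rceil$. Then $s\geq C_2^{-1}\theta4^{-j}$, where $C_2$ depends on $n,\Lambda$ and $M$, and \eqref{eq:small} implies that $\gamma(E_{j+1})\leq4^{-M}\gamma(E_j)$. Set $\delta_\theta=\varepsilon_0(\theta/C_2)^M$. If
\[
\gamma(E_j)\leq4^{-jM}\delta_\theta\gamma(B),
\]
then \eqref{eq:small} holds, and so the same bound holds for $j+1$. The bound is true for $j=0$, hence it is true for all $j$. The set $\frac12B\cap\{u>\theta\}$ is contained in every $E_j$, so it has capacity zero, and therefore measure zero.
\end{proof}

\section{The lower bound and the Harnack inequality}\label{secHarnack}

\subsection{The lower bound}\label{secLower}

We first need a Caccioppoli inequality. If the cutoff function is a potential for the adjoint, then the drift does not have to be estimated at all.

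\begin{lemma}\label{Caccioppoli}
Let $\overline{4B}\subseteq\Omega$, and let $v\in W^{1,2}(4B)$ be a subsolution with $0\leq v\leq1$. Then
\[
\int_{2B}|\nabla v|_a^2\leq C\gamma(B).
\]
\end{lemma}
\begin{proof}
Let $\phi$ be the potential $P^t_{2B}$ in $4B$. Since $F$ is antisymmetric, we have the identity
\[
\ell(v,v\phi^2)-\ell(v^2\phi,\phi)=\int_{4B}\phi^2A\nabla v\cdot\nabla v-\int_{4B}v^2A\nabla\phi\cdot\nabla\phi.
\]
We have $\ell(v,v\phi^2)\leq0$, and $\ell(v^2\phi,\phi)\geq0$ by \eqref{eq:pos}. Therefore $\int_{2B}A\nabla v\cdot\nabla v\leq\gamma_{4B}(2B)$. Finally, \eqref{eq:compare} and \eqref{D} in the ball $2B$ give
\[
\gamma_{4B}(2B)\leq C\gamma_{4B}(B)\leq C\capa_B(B)\leq C\gamma(B).\qedhere
\]
\end{proof}

The next estimate is the analogue of the reverse Moser estimate, with capacity in place of measure.

\begin{prop}\label{Growth}
For every $\delta>0$ there exists $\varepsilon>0$, depending on $n,\Lambda,M$ and $\delta$, with the following property. If $\overline{4B}\subseteq\Omega$, $u\in W^{1,2}(4B)$ is a nonnegative supersolution, and
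\[
\gamma(B\cap\{u\geq1\})\geq\delta\gamma(B),
\]
then $u\geq\varepsilon$ in $\frac12B$.
\end{prop}
\begin{proof}
For $k\geq0$, Lemma~\ref{Caccioppoli} applies to $(1-e^ku)^+$. It shows that
\begin{equation}\label{eq:band}
\int_{2B\cap\{e^{-k-1}\leq u<e^{-k}\}}\frac{|\nabla u|_a^2}{u^2}\leq C\gamma(B).
\end{equation}
Let $N\geq1$ be an integer. Choose $\eta\in C^1(\bR)$ supported in $[0,N+1]$, nondecreasing in $[0,1]$ and equal to $1$ in $[1,N]$, with $0\leq\eta\leq1$, $|\eta'|\leq2$ and $\int\eta=N$. Define
\[
H(t)=\frac1N\int_{-\infty}^{\log(1/t)}\eta\quad\text{for }t>0,\qquad H(t)=1\quad\text{for }t\leq0.
\]
Then $H=0$ in $[1,\infty)$ and $H=1$ in $(-\infty,e^{-N-1}]$. Moreover, for $t>0$,
\[
H'(t)=-\frac{\eta(\log(1/t))}{Nt}\leq0,\qquad H''(t)=\frac{(\eta+\eta')(\log(1/t))}{Nt^2}.
\]
In particular, $H''$ can be negative only in $[e^{-N-1},e^{-N}]$. Since $u$ is a supersolution and $H'\leq0$, Lemma~\ref{Composition} applies. Using \eqref{eq:band} for $k=0,\dots,N$ in the term $H'(u)^2$, and only for $k=N$ in the term $H''(u)^-$, we obtain
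\[
\cE_{2B}(H(u))\leq C\left(\frac{N+1}{N^2}+\frac1N\right)\gamma(B).
\]
Set $T=B\cap\{u<e^{-N-1}\}$. Then $H(u)$ is a competitor for $\capa_B(B\cap\{u\geq1\},T)$, so \eqref{P} and \eqref{eq:compare} give
\[
\min\{\delta\gamma(B),\gamma(T)\}\leq\frac CN\gamma(B).
\]
Choose $N$ such that $C/N<\min\{\delta,\delta_{1/2}\}$. Then $\gamma(T)\leq\delta_{1/2}\gamma(B)$, and Proposition~\ref{DeGiorgi} applies to $1-e^{N+1}u$. It shows that $u\geq\frac12e^{-N-1}$ in $\frac12B$.
\end{proof}

\subsection{The Harnack inequality, and its stability}

Combining the upper and lower bounds, we obtain the main theorem.

\begin{thm}\label{Criterion}
Let $a$ and $\beta$ be as in Section~\ref{secDef}, and let $A\in\cM(a,\Lambda)$. The operator
\[
Lu=-\dive(A\nabla u)+\beta\nabla u
\]
satisfies \eqref{H} for some $K$ if and only if the pair $(a,\beta)$ satisfies \eqref{D} and \eqref{P} for some $M$. In one direction $M$ depends only on $n,\Lambda$ and $K$, and in the other $K$ depends only on $n,\Lambda$ and $M$.
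\end{thm}
\begin{proof}
Necessity is Proposition~\ref{Necessity}, so assume \eqref{D} and \eqref{P}. By a chaining argument and a dilation, it is enough to show that $\sup_{B_1}u\leq C\inf_{B_1}u$ when $u\geq0$ is a solution in a neighborhood of $\overline{B_{50}}\subseteq\Omega$.

Let $B_{16s}(y)\subseteq B_{50}$. By \eqref{D}, the ball $B_s(y)$ carries a fixed fraction of the capacity of $B_{4s}(y)$. So Proposition~\ref{Growth}, in the ball $B_{4s}(y)$, gives $p>0$, depending on $n,\Lambda$ and $M$, such that
\begin{equation}\label{eq:spread}
\inf_{B_{2s}(y)}u\geq2^{-p}\inf_{B_s(y)}u.
\end{equation}

Now let $y$ be a point at which $(2-|x|)^pu(x)$ attains its maximum over $\overline{B_2}$. We may assume that this maximum is positive. Set $\tau=\frac12(2-|y|)$ and $B=B_\tau(y)$. Then
\begin{equation}\label{eq:maxPoint}
\sup_{B_1}u\leq(2\tau)^pu(y),\qquad\sup_Bu\leq2^pu(y).
\end{equation}
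The function $v=(u-\frac12u(y))/(2^pu(y))$ is a continuous solution with $v\leq1$ in $B$, and $v(y)=2^{-p-1}$. So the conclusion of Proposition~\ref{DeGiorgi} fails for $v$ and $\theta=2^{-p-2}$. It follows that
\[
\gamma\left(B\cap\{u>\tfrac12u(y)\}\right)>\delta_\theta\gamma(B).
\]
By Proposition~\ref{Growth}, $u\geq C^{-1}u(y)$ in $B_{\tau/2}(y)$. We apply \eqref{eq:spread} repeatedly, until the radius lies in $[3,6)$. The resulting ball contains $B_1$, hence $\inf_{B_1}u\geq C^{-1}(\tau/12)^pu(y)$. Together with \eqref{eq:maxPoint}, this completes the proof.
\end{proof}

Since the criterion does not involve $A$, it implies stability.

\begin{thm}\label{Stability}
Let $a$ and $\beta$ be as in Section~\ref{secDef}, let $A,A'\in\cM(a,\Lambda)$, and let $s\in\bR\setminus\{0\}$. If $-\dive(A\nabla u)+\beta\nabla u$ satisfies \eqref{H} with constant $K$, then
\[
-\dive(A'\nabla u)+s\beta\nabla u
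\]
satisfies \eqref{H}, with a constant that depends only on $n,\Lambda,K$ and $s$.
\end{thm}
\begin{proof}
By Theorem~\ref{Criterion}, the pair $(a,\beta)$ satisfies \eqref{D} and \eqref{P}. We claim that $(a,-\beta)$ does too. Indeed, $L$ and $L^t$ have the same capacity $\gamma$, so \eqref{eq:compare} shows that changing the sign of $\beta$ changes $\capa_B(E)$ by a bounded factor. Also, the substitution $\psi\mapsto1-\psi$ shows that $\capa_B(E_0,E_1)$ for $-\beta$ is equal to $\capa_B(E_1,E_0)$ for $\beta$. This proves the claim. We now divide the equation by $|s|$, and apply Theorem~\ref{Criterion} to the matrix $A'/|s|$ and the drift $\pm\beta$.
\end{proof}

\subsection{Operators with all the lower order coefficients}

We return to the operator $\cL$, whose adjoint is $\cL^tw=-\dive(A^T\nabla w+cw)+b\nabla w+dw$. The next theorem assumes that $\cL$ and $\cL^t$ have positive solutions. This is a natural setting for \eqref{H}: in a connected open set, a nontrivial nonnegative solution for $\cL$ is positive, and if $\cL$ has a positive solution, then so does $\cL^t$ (see \cite{Pin}).

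\begin{thm}\label{General}
Let $A\in\cM(I,\Lambda)$, $b,c\in L^p_{\loc}(\Omega)$ and $d\in L^{p/2}_{\loc}(\Omega)$ for some $p>n$. Let $h,h^*$ be any positive solutions to $\cL h=0$ and $\cL^th^*=0$ in $\Omega$, and set
\[
a=hh^*I,\qquad\beta=hA^T\nabla h^*-h^*A\nabla h+hh^*(c-b).
\]
Then $\cL$ satisfies \eqref{H} if and only if, for some $M$, the pair $(a,\beta)$ satisfies \eqref{D} and \eqref{P}, and $\sup_Bh\leq M\inf_Bh$ for every admissible ball $B$. In that case, the quotients $w/h^*$, where $w\geq0$ solves $\cL^tw=0$, also satisfy \eqref{H}. The constants depend only on each other, $n$ and $\Lambda$.
\end{thm}
\begin{proof}
Let $\cL(\cdot,\cdot)$ be the bilinear form of $\cL$. If $v,\varphi\in W^{1,2}_{\loc}\cap L^\infty_{\loc}$ and one of them has compact support, then $\cL(h,h^*v\varphi)=0$. Hence, by the product rule,
\begin{equation}\label{eq:transform}
\cL(hv,h^*\varphi)=\cL(hv,h^*\varphi)-\cL(h,h^*v\varphi)=\int_\Omega\left(hh^*A\nabla v\cdot\nabla\varphi+\varphi\,\beta\nabla v\right).
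\end{equation}
For $\varphi=1$ and $v\in C_c^\infty(\Omega)$, the left hand side vanishes, so $\dive\beta=0$. The functions $h,h^*$ are locally H\"older continuous \cite[Chapter 8]{GT}. So the usual Caccioppoli inequality gives, locally, $\int_{B_s(x)}(|\nabla h|^2+|\nabla h^*|^2)\leq C's^{n-2+2\alpha}$ for some $C',\alpha>0$. Thus Lemma~\ref{Stream} applies to $\beta$.

Set $Lv=-\dive(hh^*A\nabla v)+\beta\nabla v$, and note that $hh^*A\in\cM(a,\Lambda)$. Solutions for $\cL$ and for $L$ are locally bounded, so \eqref{eq:transform} shows that $\cL u=0$ if and only if $L(u/h)=0$. Therefore $\cL$ satisfies \eqref{H} if and only if $L$ does and $h$ satisfies the stated bound. The equivalence now follows from Theorem~\ref{Criterion}. In the same way, $\cL^tw=0$ if and only if $L^t(w/h^*)=0$, and $L^t$ satisfies \eqref{H} by Theorem~\ref{Stability}.
\end{proof}

For operators in nondivergence form, the statement about $w/h^*$ is due to Bauman \cite{Bau}.

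\subsection{Some consequences}

For divergence free drifts and uniformly elliptic matrices, we recover the form of the Harnack inequality in \cite{Sak}, right hand sides included. The case $\beta=0$, $f=g=0$ is the elliptic Harnack inequality of \cite{SSSZ}.

\begin{cor}\label{DivFree}
Let $n\geq3$, and let $\beta$ be a divergence free drift such that $-\Delta+\beta\nabla$ satisfies \eqref{H}. Let $A\in\cM(I,\Lambda)$, $s\neq0$, and $\beta'=\dive F'$, where $F'\in BMO(\bR^n)$ is antisymmetric and locally bounded. If $B$ is admissible and $u\in W^{1,2}(2B)$ is a nonnegative solution to
\[
-\dive(A\nabla u)+(s\beta+\beta')\nabla u=-\dive f+g,
\]
then
\[
\sup_Bu\leq C\inf_Bu+C\|f\|_{L^{n,1}(2B)}+C\|g\|_{L^{\frac n2,1}(2B)},
\]
where $C$ depends only on $n,\Lambda,K,s$ and $\|F'\|_{BMO}$.
\end{cor}
\begin{proof}
By Theorems~\ref{Stability} and \ref{Criterion}, the pair $(I,s\beta)$ satisfies \eqref{D} and \eqref{P}. The div-curl estimate of \cite{CLMS} states that
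\[
\left|\int_{\bR^n}F'\nabla\psi\cdot\nabla\varphi\right|\leq C_n\|F'\|_{BMO}\|\nabla\psi\|_2\|\nabla\varphi\|_2.
\]
Any $\psi\in W^{1,2}(D)$, where $D$ is a ball, can be extended to $\bR^n$ with a comparable Dirichlet integral. So $\beta'\nabla\psi=\dive V'$ in $D$, with $\|V'\|_{L^2(D)}\leq C\|\nabla\psi\|_{L^2(D)}$. Hence the energies \eqref{eq:energy} for $s\beta$ and for $s\beta+\beta'$ are comparable, and Theorem~\ref{Criterion} gives the case $f=g=0$.

In general, let $v\in W_0^{1,2}(2B)$ solve the same equation as $u$. In $2B$, the operator is in divergence form, with a bounded matrix whose symmetric part is that of $A$. The constant in the maximum principle of \cite[Proposition 3.3]{Sak} depends on the matrix only through its lower ellipticity bound. Therefore $|v|\leq k$, where $k=C\|f\|_{L^{n,1}(2B)}+C\|g\|_{L^{\frac n2,1}(2B)}$. We conclude by applying \eqref{H} to $u-v+k$.
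\end{proof}

The next corollary reduces to the theorem of Krylov and Safonov when $A=S$, and to Moser's theorem when $S=I$ and $m=1$. The smoothness of $S$ does not enter the constant.

\begin{cor}\label{Mixed}
Let $S\in\cM(I,\Lambda)$ be smooth and symmetric, and let $m>0$ be a smooth solution to $\sum_{i,j}\partial_i\partial_j(mS_{ij})=0$. For every measurable $A\in\cM(I,\Lambda)$, the equation
\[
\sum_{i,j}S_{ij}\partial_i\partial_ju+\frac1m\dive\big(m(A-S)\nabla u\big)=0
\]
satisfies \eqref{H}, with a constant that depends only on $n$ and $\Lambda$.
\end{cor}
\begin{proof}
The field $\beta=\dive(mS)$ is smooth and divergence free, and the equation means that $-\dive(mA\nabla u)+\beta\nabla u=0$. For $A=S$, it satisfies \eqref{H} by \cite{KrS}. Since $mS,mA\in\cM(mI,\Lambda)$, Theorem~\ref{Stability} completes the proof.
\end{proof}

\begin{remark}\label{Green}
Let $n\geq3$, suppose that $L$ satisfies \eqref{H}, and let $G$ be its Green's function in $2B$, where $B$ is admissible (see \cite{GW}). For distinct $x,y\in\frac13B$, set $B'=B_{|x-y|}(y)$. Then
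\[
C^{-1}\leq G(x,y)\capa_B(B')\leq C.
\]
Indeed, let $m_1$ and $m_2$ be the minimum and maximum of $G(\cdot,y)$ on $\partial B'$, so that $m_2\leq Cm_1$. The function $w=\min\{G(\cdot,y),m_2\}$ is equal to $G(\cdot,y)$ outside $B'$, and $w\geq m_1$ in $B'$. Since $P^t_{B'}=1$ in $B'$, we have $\ell(w,P^t_{B'})=1$, and \eqref{eq:between} gives $m_1\gamma_{2B}(B')\leq1\leq m_2\gamma_{2B}(B')$. In particular, Green's functions for all $A\in\cM(a,\Lambda)$ are comparable in $\frac13B$. For $a=I$ and $\beta=0$, this is the theorem of Littman, Stampacchia and Weinberger \cite{LSW}.
\end{remark}

\section{Optimality of the assumptions}\label{secOpt}

We first show that \eqref{D} and \eqref{P} do not place $\beta$ in any scale invariant space. In particular, Corollary~\ref{DivFree} applies to drifts for which the sector condition fails.

We use two standard facts about $H$-convergence of uniformly elliptic matrices \cite{JKO}. This convergence is metrizable, and it is not affected by perturbations that tend to $0$ uniformly.
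\begin{enumerate}
\item[(a)] If the matrices $H$-converge, then a locally bounded sequence of solutions has a subsequence that converges locally uniformly to a solution for the limit matrix. (The uniform convergence comes from De Giorgi's theorem.)
\item[(b)] Let $A(x,y,z)$ be smooth, uniformly elliptic and periodic in $y$ and $z$. If $\varepsilon_1\to0$ and $\varepsilon_2/\varepsilon_1\to0$, then $A(x,x/\varepsilon_1,x/\varepsilon_2)$ $H$-converges to the matrix obtained by homogenizing first in $z$ and then in $y$ \cite{AB}.
\end{enumerate}

\begin{prop}\label{Example}
There exists a smooth divergence free field $\beta$ in $\bR^n$ such that $-\Delta+\beta\nabla$ satisfies \eqref{H} in $\bR^n$, while, for some field $\varphi\in C_c^\infty(B_1)$,
\[
\sup_{R>0}\int_{\bR^n}R\beta(Rx)\cdot\varphi(x)\,dx=\infty.
\]
\end{prop}
\begin{proof}
Consider the periodic antisymmetric matrix
\[
\Phi_{ij}(x)=\sin x_i\sin x_j(\cos x_i-\cos x_j).
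\]
It satisfies $\Phi(0)=0$, and $\Phi(Ox)=O\Phi(x)O^T$ for every signed permutation matrix $O$. The homogenized matrix of a periodic matrix with this symmetry commutes with all such $O$, so it is scalar. In particular, $I+\Phi$ homogenizes to $\vartheta I$, where $\vartheta-1$ is the mean of $|\nabla\chi|^2$ and $\chi$ is the corrector in the first coordinate direction. Since $(\dive\Phi)_1\not\equiv0$, the corrector is not constant, so $\vartheta>1$. By Moser's theorem, there is a constant $K_*$ such that \eqref{H} holds for all matrices $I+\Psi$, with $\Psi$ antisymmetric and $\|\Psi\|_\infty\leq\|\Phi\|_\infty$.

Set $F_0=0$ and $\sigma_0=N_0=1$. We define inductively
\[
F_k(x)=F_{k-1}(x)+\sigma_{k-1}\Phi(x/N_k),
\]
where $N_k$ is a large multiple of $N_{k-1}$, and we let $\sigma_kI$ be the homogenized matrix of $I+F_k$. We claim that, for all sufficiently large $N_k$,
\begin{equation}\label{eq:claim}
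I+F_k\ \text{ satisfies \eqref{H} with constant }\ K_k=(2-2^{-k})K_*,\qquad\text{and}\qquad\sigma_k\geq\tfrac{1+\vartheta}2\sigma_{k-1}.
\end{equation}

Suppose that the first assertion holds for $k-1$, and that it fails for $k$ along a sequence of values $N_k=N\to\infty$, in balls $B_{r_N}(x_N)$. After rescaling, we obtain positive solutions $u_N$ in $B_2$, with $u_N(0)=1$ and $\sup_{B_1}u_N>K_k\inf_{B_1}u_N$, for the matrices
\[
I+F_{k-1}(x_N+r_Nx)+\sigma_{k-1}\Phi\big((x_N+r_Nx)/N\big).
\]
These matrices are bounded uniformly in $N$, so the functions $u_N$ are locally bounded above and below. Passing to a subsequence, and using periodicity, we are in one of three cases.
\begin{enumerate}
\item[i)] If $r_N$ is bounded, then the matrices converge uniformly in $B_2$ to $I+F_{k-1}(x_0+rx)$ plus a constant antisymmetric matrix, for some $x_0$ and some $r\geq0$. The constant matrix does not affect the equation.
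\item[ii)] If $r_N\to\infty$ and $r_N/N$ is bounded, then they $H$-converge to $\sigma_{k-1}(I+\Phi(x_0+rx))$, for some $x_0$ and some $r\geq0$. Here we use (b), and the fact that adding a constant antisymmetric matrix to a periodic matrix adds the same constant to its homogenized matrix.
\item[iii)] If $r_N/N\to\infty$, then they $H$-converge to $\vartheta\sigma_{k-1}I$, again by (b).
\end{enumerate}
In each case, the limit equation satisfies \eqref{H} with constant $K_{k-1}<K_k$. By (a), this contradicts the choice of $u_N$.

For the second assertion, we use case iii) with $r_N$ growing so fast that the distance of the rescaled matrices from $\sigma_kI$, in the metric of $H$-convergence, tends to $0$. It follows that $\sigma_k\to\vartheta\sigma_{k-1}$ as $N_k\to\infty$. This proves \eqref{eq:claim}.

Now fix $\varphi\in C_c^\infty(B_1)$ with $\int\dive\Phi\cdot\varphi=1$. We have $\Phi(0)=0$, and $F_{k-1}(Nx)$ converges weakly to a constant as $N\to\infty$. So we can also take $N_k$ so large that
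\[
\|F_k-F_{k-1}\|_{C^k(B_{kN_{k-1}})}\leq2^{-k},\qquad\left|\int\dive\big(F_{k-1}(N_kx)\big)\cdot\varphi\right|\leq1.
\]
Then $F_k$ converges in $C^\infty_{\loc}$ to an antisymmetric matrix $F$, and we set $\beta=\dive F$. A nonnegative solution for $I+F$ in $2B$ is a locally uniform limit of the solutions for $I+F_k$ with the same boundary values in any slightly smaller ball. Hence $-\Delta+\beta\nabla$ satisfies \eqref{H} with constant $2K_*$. On the other hand, $F(N_kx)=F_{k-1}(N_kx)+\sigma_{k-1}\Phi(x)+O(1)$ in $B_1$, so
\[
\int N_k\beta(N_kx)\cdot\varphi(x)\,dx=\sigma_{k-1}+O(1)\xrightarrow[k\to\infty]{}\infty.\qedhere
\]
\end{proof}

Finally, we show that the assumption $\dive\beta=0$ cannot be removed from Theorem~\ref{Stability}.

\begin{remark}\label{NeedDivFree}
Let $c=(\cos x_1,0,\dots,0)$. Then
\[
-\Delta u+c\nabla u=-e^{\sin x_1}\dive\left(e^{-\sin x_1}\nabla u\right),
\]
so this operator satisfies \eqref{H} in $\bR^n$, by Moser's theorem. Now take $A=(2+\cos x_1)^{-1}I$. The function
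\[
u(x)=\int_{-\infty}^{x_1}(2+\cos t)\exp\left(\tfrac t2+2\sin t+\tfrac14\sin2t\right)dt
\]
solves $-\dive(A\nabla u)+c\nabla u=0$ in $\bR^n$, and it is comparable to $e^{x_1/2}$. Hence \eqref{H} fails in large balls. So no condition on $b,c,d$ alone can characterize \eqref{H} for $\cL$. In Theorem~\ref{General}, the interaction between $A$ and the lower order coefficients is recorded by $h$ and $h^*$.
\end{remark}

\begin{thebibliography}{AADKM}
\small

\bibitem[AB]{AB} G. Allaire and M. Briane, \emph{Multiscale convergence and reiterated homogenisation}, Proc. Roy. Soc. Edinburgh Sect. A 126 (1996), 297--342.

\bibitem[AADKM]{AADKM} S. Armstrong, B. Avelin, C. De Filippis, T. Kuusi and G. Mingione, \emph{Coarse-grained ellipticity and De Giorgi-Nash-Moser theory}, arXiv:2601.05690.

\bibitem[AAKT]{AAKT} S. Armstrong, B. Avelin, T. Kuusi and A. Turpeinen, \emph{Coarse ellipticity and De Giorgi-Nash-Moser theory in the optimal range}, arXiv:2610.11879.

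\bibitem[AV]{AV} S. Armstrong and V. Vicol, \emph{Anomalous diffusion by fractal homogenization}, Ann. PDE 11 (2025).

\bibitem[Bar]{Bar} M. T. Barlow, \emph{Some remarks on the elliptic Harnack inequality}, Bull. London Math. Soc. 37 (2005), 200--208.

\bibitem[BCM]{BCM} M. T. Barlow, Z.-Q. Chen and M. Murugan, \emph{Stability of EHI and regularity of MMD spaces}, arXiv:2008.05152.

\bibitem[BM]{BM} M. T. Barlow and M. Murugan, \emph{Stability of the elliptic Harnack inequality}, Ann. of Math. 187 (2018), 777--823.

\bibitem[Bas]{Bas} R. F. Bass, \emph{A stability theorem for elliptic Harnack inequalities}, J. Eur. Math. Soc. 15 (2013), 857--876.

\bibitem[Bau]{Bau} P. Bauman, \emph{Positive solutions of elliptic equations in nondivergence form and their adjoints}, Ark. Mat. 22 (1984), 153--173.

\bibitem[BO]{BO} G. Ben Arous and H. Owhadi, \emph{Super-diffusivity in a shear flow model from perpetual homogenization}, Comm. Math. Phys. 227 (2002), 281--302.

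\bibitem[CLMS]{CLMS} R. Coifman, P.-L. Lions, Y. Meyer and S. Semmes, \emph{Compensated compactness and Hardy spaces}, J. Math. Pures Appl. 72 (1993), 247--286.

\bibitem[EB]{EB} S. Eriksson-Bique, \emph{On the resistance conjecture}, preprint, 2026.

\bibitem[GL]{GL} A. Gaudilli\`ere and C. Landim, \emph{A Dirichlet principle for non reversible Markov chains and some recurrence theorems}, Probab. Theory Related Fields 158 (2014), 55--89.

\bibitem[GT]{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[Gri]{Gri} A. Grigor'yan, \emph{The heat equation on noncompact Riemannian manifolds}, Mat. Sb. 182 (1991), 55--87.

\bibitem[GW]{GW} M. Gr\"uter and K.-O. Widman, \emph{The Green function for uniformly elliptic equations}, Manuscripta Math. 37 (1982), 303--342.

\bibitem[GM]{GM} J. Guerand and C. Mouhot, \emph{Quantitative De Giorgi methods in kinetic theory}, J. \'Ec. polytech. Math. 9 (2022), 1159--1181.

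\bibitem[JKO]{JKO} V. V. Jikov, S. M. Kozlov and O. A. Oleinik, \emph{Homogenization of differential operators and integral functionals}, Springer, 1994.

\bibitem[KS]{KS} D. Kinderlehrer and G. Stampacchia, \emph{An introduction to variational inequalities and their applications}, Academic Press, 1980.

\bibitem[KrS]{KrS} N. V. Krylov and M. V. Safonov, \emph{A property of the solutions of parabolic equations with measurable coefficients}, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980), 161--175.

\bibitem[LMS]{LMS} C. Landim, M. Mariani and I. Seo, \emph{Dirichlet's and Thomson's principles for non-selfadjoint elliptic operators with application to non-reversible metastable diffusion processes}, Arch. Ration. Mech. Anal. 231 (2019), 887--938.

\bibitem[Lan]{Lan} E. M. Landis, \emph{Second order equations of elliptic and parabolic type}, Amer. Math. Soc., 1998.

\bibitem[LS]{LS} J. Lierl and L. Saloff-Coste, \emph{Parabolic Harnack inequality for time-dependent non-symmetric Dirichlet forms}, arXiv:1205.6493.

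\bibitem[LSW]{LSW} W. Littman, G. Stampacchia and H. F. Weinberger, \emph{Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa 17 (1963), 43--77.

\bibitem[Maz]{Maz} V. G. Maz'ya, \emph{Sobolev spaces}, second edition, Springer, 2011.

\bibitem[MV]{MV} V. G. Maz'ya and I. E. Verbitsky, \emph{Form boundedness of the general second-order differential operator}, Comm. Pure Appl. Math. 59 (2006), 1286--1329.

\bibitem[Mos]{Mos} J. Moser, \emph{On Harnack's theorem for elliptic differential equations}, Comm. Pure Appl. Math. 14 (1961), 577--591.

\bibitem[Mou]{Mou} M. Mourgoglou, \emph{Regularity theory and Green's function for elliptic equations with lower order terms in unbounded domains}, arXiv:1904.04722.

\bibitem[NU]{NU} A. I. Nazarov and N. N. Ural'tseva, \emph{The Harnack inequality and related properties for solutions to elliptic and parabolic equations with divergence-free lower-order coefficients}, arXiv:1011.1888.

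\bibitem[Pin]{Pin} Y. Pinchover, \emph{Topics in the theory of positive solutions of second-order elliptic and parabolic partial differential equations}, Proc. Sympos. Pure Math. 76, Part 1, Amer. Math. Soc., 2007.

\bibitem[QX]{QX} Z. Qian and G. Xi, \emph{Parabolic equations with singular divergence-free drift vector fields}, arXiv:1612.07727.

\bibitem[Sak]{Sak} G. Sakellaris, \emph{Scale invariant regularity estimates for second order elliptic equations with lower order coefficients in optimal spaces}, arXiv:2005.14086.

\bibitem[SC]{SC} L. Saloff-Coste, \emph{A note on Poincar\'e, Sobolev, and Harnack inequalities}, Internat. Math. Res. Notices (1992), 27--38.

\bibitem[SSSZ]{SSSZ} G. Seregin, L. Silvestre, V. \v Sver\'ak and A. Zlato\v s, \emph{On divergence-free drifts}, J. Differential Equations 252 (2012), 505--540.

\bibitem[Sta]{Sta} G. Stampacchia, \emph{Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus}, Ann. Inst. Fourier 15 (1965), 189--258.

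\end{thebibliography}

\end{document}
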